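# Exact high-temperature asymptotics of the directed polymer free energy in two dimensions and on fractals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of the directed polymer on $\mathbb Z^2$ satisfies $F(\beta)\sim c_0e^{-\pi/\sigma^2(\beta)}$ as $\beta\to0$, and we prove the same for the moment Lyapunov exponents of every positive order. The constants are universal. They are the Lyapunov exponents of the critical 2d stochastic heat flow, whose existence we establish. This proves two conjectures of Berger and Nakajima. We also resolve the two conjectures of Kajino, Konishi and Nakashima for graphs of spectral dimension less than two. The first holds. The second holds on linearly repetitive graphs such as the Sierpinski gasket, and fails in general. The main tools are a moment comparison inequality for general disorder and a finite-size estimate that is uniform in the temperature.

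## 1. Introduction

### Setting

Let $G=(V,E)$ be an infinite connected graph with root $o$ and symmetric edge weights $\mu_{xy}$ bounded above and below. Loops are allowed. Put $\mu_x=\sum_y\mu_{xy}$. Let $S$ be the walk with kernel $P(x,y)=\mu_{xy}/\mu_x$, and put $p_n(x,y)=P^n(x,y)/\mu_y$. As in [KKN], we assume that for some $d_f>0$, $d_w>1$ and all $R,n\ge1$,
$$\mu(B(x,R))\asymp R^{d_f},\qquad p_n(x,y)\le Cn^{-d_s/2}\exp\Big(-c\big(d(x,y)^{d_w}/n\big)^{1/(d_w-1)}\Big),\tag{1}$$
where $d_s=2d_f/d_w$. In particular $\mu_x\asymp1$. For $\mathbb Z^2$ we take $\mu_x=1$, and $d_f=d_w=d_s=2$.

Let $\omega(n,x)$, $n\ge0$, be i.i.d. with mean $0$, variance $1$ and $\mathbb Ee^{a|\omega|}<\infty$ for some $a>0$. For small $\beta>0$ put
$$\xi=\frac{e^{\beta\omega}}{\mathbb Ee^{\beta\omega}},\qquad \sigma^2=\operatorname{Var}\xi\sim\beta^2,\qquad Z_n(x)=E_x\prod_{j=1}^n\xi(j,S_j),\qquad Z_n(\nu)=\sum_x\nu(x)Z_n(x).$$
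The free energy and, on $\mathbb Z^2$, the Lyapunov exponent of order $p>0$ are
$$F(\beta)=\lim_n\tfrac1n\mathbb E\log Z_n(x),\qquad F_p(\beta)=\lim_n\tfrac1n\log\mathbb EZ_n(x)^p .$$
These limits exist and do not depend on $x$; see [KKN, Proposition 1.1] and [BN]. In [KKN], $F$ is written $F_q-F_a$, and all exponential moments are assumed. Under our weaker assumption one may read $\limsup$ in the definition of $F$ without changing any proof below. Since $Z_n$ is a martingale, $\mathbb E\log Z_n$ and $\mathbb EZ_n^p$ are monotone in $n$.

### Previous results

For $d_s<2$, Kajino, Konishi and Nakashima [KKN] proved $-F(\beta)\asymp\beta^{4/(2-d_s)}$ under two-sided heat kernel bounds. The upper bound on $F$ is also in [CSeZ]. Exact asymptotics were known on $\mathbb Z$, where Nakashima [Na] proved $F(\beta)\sim-\beta^4/6$ using the scaling limit of [AKQ]. In [KKN, §1.3] it is conjectured that, under a local limit theorem:

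1. the partition function converges to the total mass of a stochastic heat equation;
2. the rescaled free energy converges to the free energy of that equation.

On $\mathbb Z^2$, the critical case, Lacoin [La] proved $F<0$, and Berger and Lacoin [BL] proved $\log|F|\sim-\pi/\beta^2$. The best known result is
$$-F(\beta)\asymp e^{-\pi/\sigma^2}.$$
The upper bound on $F$ is due to Berger, Caravenna and Turchi [BCT], and the lower bound to Berger and Nakajima [BN]. The paper [BN] also finds the order of $F_p$ for $p\le2$ and shows $F_2\sim16e^{-\pi}e^{-\pi/\sigma^2}$. Its Conjectures 1 and 2 state that $e^{\pi/\sigma^2}F$ and every $e^{\pi/\sigma^2}F_p$, $p\neq 1$, have nonzero limits.

### New results

Let $\alpha=\gamma+4\log2-\pi$, where $\gamma$ is Euler's constant. Fix $\theta\in\mathbb R$ and a continuous compactly supported probability density $\varphi$ on $\mathbb R^2$. Put
$$N=\lfloor e^{\theta-\alpha+\pi/\sigma^2}\rfloor,\qquad \nu_N(x)=\int_{|y-x/\sqrt N|_1\le1/\sqrt N}\varphi(y)\,dy\quad(x\in\mathbb Z^2,\ x_1+x_2\text{ even}).\tag{2}$$
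Since $\pi\sum_{n=1}^Np_{2n}(0,0)=\log N+\alpha+o(1)$, this is the critical window with parameter $\theta$. Caravenna, Sun and Zygouras [CSZ2] (see also [BCT, §2.1]) proved that for each $t>0$,
$$Z_{\lfloor tN\rfloor}(\nu_N)\Rightarrow\mathscr Z_t^\theta(\varphi)\qquad(\beta\to0).\tag{3}$$
Here $\mathscr Z^\theta$ is the critical 2d stochastic heat flow, normalized to have mean one. Its law does not depend on that of $\omega$.

**Theorem 1.** *On $\mathbb Z^2$ there are finite constants $c_p$, $p\ge0$, independent of the law of $\omega$, such that*
$$\lim_{\beta\to0}e^{\pi/\sigma^2}F(\beta)=c_0,\qquad\lim_{\beta\to0}e^{\pi/\sigma^2}F_p(\beta)=c_p\quad(p>0).$$
*They satisfy $-8e^{-\pi}\le c_0<0$ and $c_p\ne0$ for $p\ne1$. For all $\theta$ and $\varphi$,*
$$\lim_{t\to\infty}\tfrac1t\mathbb E\log\mathscr Z^\theta_t(\varphi)=e^{\theta-\alpha}c_0,\qquad\lim_{t\to\infty}\tfrac1t\log\mathbb E\mathscr Z_t^\theta(\varphi)^p=e^{\theta-\alpha}c_p .$$

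For $d_s<2$ we use the following two-variable form of the local limit theorem of [CH]. Let $\tau\in\{1,2\}$ be the period of the walk. The data are a proper pointed metric space $(X,\rho,o)$, a Radon measure $\mathfrak m$ of full support, a continuous kernel $\bar p_t(x,y)>0$, integers $N_k\to\infty$, and maps $\iota_k:V\to X$ with $\iota_ko=o$. We require:

* **(L1)** $\rho(\iota_kx,\iota_ky)\asymp N_k^{-1/d_w}d(x,y)$, uniformly in $k$.
* **(L2)** $N_k^{-d_s/2}\sum_x\mu_x\delta_{\iota_kx}\to\mathfrak m$ and $N_k^{-d_s/2}\sum_x\mu_x^2\delta_{\iota_kx}\to\chi\mathfrak m$ vaguely, for a constant $\chi>0$.
* **(L3)** $N_k^{d_s/2}p_n(x,y)-\tau\bar p_{n/N_k}(\iota_kx,\iota_ky)\to0$, uniformly over $n\equiv d(x,y)\pmod\tau$ with $(n/N_k,\iota_kx,\iota_ky)$ in a compact subset of $(0,\infty)\times X^2$.

The second limit in (L2) determines the intensity of the noise. Let $\mathcal W$ be white noise with intensity $dt\otimes\mathfrak m$. The total mass of the stochastic heat equation started from $\delta_{x_0}$ is, with $t_0=0$,
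$$\mathcal Z_t(x_0)=1+\sum_{j\ge1}\hat\beta^j\int_{0<t_1<\dots<t_j<t}\int_{X^j}\prod_{i=1}^j\bar p_{t_i-t_{i-1}}(x_{i-1},x_i)\,\mathcal W(dt_i,dx_i).$$
Call $G$ *linearly repetitive* if there is $C$ such that every ball $B(x,R)$, $R\ge1$, is isomorphic as a rooted weighted graph to some $B(x',R)$ with $d(o,x')\le CR$.

**Theorem 2.** *Assume $d_s<2$, (L1)–(L3), and $\tau\chi\beta_k^2N_k^{1-d_s/2}\to\hat\beta^2\in(0,\infty)$.*

*(a) If $\iota_kx_k\to x$, then $Z_{\lfloor tN_k\rfloor}(x_k)$ at inverse temperature $\beta_k$ converges in law to $\mathcal Z_t(x)$.*

*(b) If $G$ is linearly repetitive, then both limits below exist and*
$$\lim_{k\to\infty}N_kF(\beta_k)=\lim_{t\to\infty}\tfrac1t\mathbb E\log\mathcal Z_t(o).$$

*(c) The Sierpinski gasket graph satisfies all these hypotheses. On it,*
$$F(\beta)=-(\Psi(\log\beta)+o(1))\,\beta^{4/(2-d_s)},$$
*where $\Psi$ is continuous, positive, $\frac12\log\frac53$-periodic and independent of the law of $\omega$.*

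*(d) Without linear repetitivity, the identity in (b) can fail.*

We do not obtain a closed form for $c_0$, and we do not decide whether $\Psi$ is constant.

Both theorems rest on the following estimate, which allows the limits $\beta\to0$ and $n\to\infty$ to be exchanged.

**Theorem 3.** *For all small $\beta$ and all integers $T\ge3$:*

*(a) If $d_s<2$ and $\beta^2N^{1-d_s/2}\le K_0$, then $|NF(\beta)-T^{-1}\sup_x\mathbb E\log Z_{TN}(x)|\le C_{K_0}T^{-1/4}$.*

*(b) On $\mathbb Z^2$, with $N,\nu_N$ as in (2), $|NF(\beta)-T^{-1}\mathbb E\log Z_{TN}(\nu_N)|\le C_{\theta,\varphi}T^{-1/4}$.*

Call $Z$ a *positive polynomial* if it is a nonzero multilinear polynomial, with nonnegative coefficients, in finitely many independent copies of $\xi$. Write $\|Z\|_q=(\mathbb E|Z|^q)^{1/q}$.

**Theorem 4.** *For small $\beta$ there is $\eta=1-O(\beta)$, depending only on $\beta$ and the law of $\omega$, such that for every positive polynomial $Z$ the function*
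$$q\mapsto q^{-\eta}\big(\log\|Z\|_q-\mathbb E\log Z\big)$$
*is nondecreasing on $(0,2]$.*

For Gaussian $\omega$ this holds with $\eta=1$, by the convexity theorem in [Ch]. Liu and Xie [LX] applied that theorem to polymers and asked for an extension to non-Gaussian disorder.

**Method and credit.** The upper bound in Theorem 3 is the fractional moment method of [CV, La]; Theorem 4 shows that it is asymptotically sharp. For the lower bound we chain blocks of duration $TN$, reversing time in every second block as in [KKN, §2]. In two dimensions the endpoint laws are singular. Theorem 4 bounds the cost of a junction by the logarithm of a logarithmic energy, and this cost is only $O(\log T)$. Logarithmic energies were used for this model in [BN]. Section 2 uses a sequential coupling in the style of Marton and Talagrand, and Section 6 uses an estimate of [DFT].

## 2. Proof of Theorem 4

**Lemma 5.** *There are $\kappa_0,C>0$, depending only on the law of $\omega$, such that the following holds for $\kappa\le\kappa_0$. Let $W:\mathbb R^M\to(0,\infty)$ be $C^2$, with $\log W$ convex and*
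$$0\le\partial_iW\le\kappa W,\qquad|\partial_i^2W|\le\kappa\,\partial_iW\qquad(1\le i\le M).$$
*If $W=W(\omega_1,\dots,\omega_M)$ has mean one, then $-\mathbb E\log W\le(1+C\kappa)\,\mathbb E[W\log W]$.*

*Proof. Step 1: one variable.* Let $h>0$ satisfy $0\le h'\le\kappa h$, $|h''|\le\kappa h'$ and $\mathbb Eh(\omega)=1$. Let $X$ have the law of $\omega$, and let $Y$ have density $h$ with respect to that law. Since $h$ is nondecreasing, the quantile coupling has $X\le Y$. We claim that
$$\mathbb E\Big[\frac{h'(Y)}{h(Y)}(Y-X)\Big]\le(2+C\kappa)\,\mathbb E[h(\omega)\log h(\omega)].\tag{4}$$

Put $a=h'(0)$. If $a=0$, then $h\equiv1$ by Gronwall's lemma. Otherwise $h'(s)/a$ and $h(s)/h(0)$ lie in $[e^{-\kappa|s|},e^{\kappa|s|}]$. Hence $h(0)=1+O(\kappa)$ and $|h(s)-h(0)-as|\le a\kappa s^2e^{\kappa|s|}$. Taking expectations gives $h(0)=1+O(a\kappa)$, so
$$h(s)-1=as+O\big(a\kappa(1+s^2)e^{\kappa|s|}\big).$$
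Since $u\log u-u+1\ge(u-1)^2/(2\max(1,u))$, we get $\mathbb E[h\log h]\ge(\frac12-C\kappa)a^2$.

Let $\Phi(s)=\int_0^se^{6\kappa|t|}dt$. The average of $|t|$ over $[x,y]$ is at least $\max(|x+y|/2,(y-x)/4)\ge|y|/3$. Jensen's inequality therefore gives $e^{2\kappa|y|}(y-x)\le\Phi(y)-\Phi(x)$. Thus the left side of (4) is at most
$$\frac a{h(0)}\mathbb E[\Phi(Y)-\Phi(X)]=\frac a{h(0)}\mathbb E[(h(\omega)-1)\Phi(\omega)]\le(1+C\kappa)a^2 .$$
This proves (4).

*Step 2: many variables.* Let $Y=(Y_1,\dots,Y_M)$ have law $W\,d\mathbb P$. Let $W_i$ be $W$ averaged over the coordinates after the $i$th. Given $Y_{<i}$, the variable $Y_i$ has density $h_i(s)=W_i(Y_{<i},s)/W_{i-1}(Y_{<i})$. The derivative hypotheses are linear in $W$, so $h_i$ satisfies the hypotheses of Step 1.

Using independent uniform variables $U_i$, construct $X_i\le Y_i$ from $(Y_{\le i},U_i)$ by the conditional quantile coupling. The $X_i$ are then independent copies of $\omega$. Convexity gives
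$$\log W(X)\ge\log W(Y)-\sum_i\partial_i\log W(Y)\,(Y_i-X_i).$$
The conditional mean of $\partial_i\log W(Y)$ given $(Y_{\le i},U_i)$ is $h_i'(Y_i)/h_i(Y_i)$. Also $\mathbb E\log W(Y)=\sum_i\mathbb E\log h_i(Y_i)=\mathbb E[W\log W]$. Take expectations and apply (4) conditionally on $Y_{<i}$. ∎

*Proof of Theorem 4.* The function $\log Z$ is convex in $\omega$. By multilinearity, $\partial_i\log Z=\beta g_i$ with $g_i\in[0,1]$ and $\partial_ig_i=\beta g_i(1-g_i)$. So $W=Z^q/\mathbb EZ^q$ satisfies
$$\partial_iW=q\beta g_iW,\qquad\partial_i^2W=\beta(1-g_i+qg_i)\,\partial_iW .$$
For $q\le2$, Lemma 5 applies with $\kappa=2\beta$. In terms of $\phi(q)=\log\mathbb EZ^q-q\,\mathbb E\log Z$, it reads $\eta\phi\le q\phi'-\phi$ with $\eta=(1+2C\beta)^{-1}$. Hence $\phi(q)/q^{1+\eta}$ is nondecreasing. ∎

From now on $\beta$ is so small that $\eta\ge\frac12$ and $\sigma\le1$. Comparing $q=1$ with $q=2$ gives
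$$\log\mathbb EZ-\mathbb E\log Z\le\frac1{2(2^\eta-1)}\log\frac{\mathbb EZ^2}{(\mathbb EZ)^2}\le2\log\frac{\mathbb EZ^2}{(\mathbb EZ)^2}.\tag{5}$$
Comparing $q<1$ with $1$ gives
$$\mathbb E\log Z\le\log\|Z\|_q\le(1-\sqrt q)\,\mathbb E\log Z\qquad\text{if }\mathbb EZ\le1.\tag{6}$$

**Lemma 6.** *If positive polynomials $Z_k$ of mean one converge in law to $\mathcal Z$, then $\mathbb E\log Z_k\to\mathbb E\log\mathcal Z$. Here $\beta$ may depend on $k$.*

*Proof.* For $q<1$, uniform integrability gives $\|Z_k\|_q\to\|\mathcal Z\|_q$. By (6), all limit points of $\mathbb E\log Z_k$ lie between $(1-\sqrt q)^{-1}\log\|\mathcal Z\|_q$ and $\log\|\mathcal Z\|_q$. Both bounds tend to $\mathbb E\log\mathcal Z$ as $q\downarrow0$. ∎

## 3. The finite-size estimate

Fix an integer $N\ge1$. Put $r=N^{1/d_w}$ and $v=\sup_x\mu(B(x,r))\asymp N^{d_s/2}$. By (1),
$$p_{tN}(x,y)\le Cv^{-1}e^{-c\,d(x,y)/(tr)}\qquad(t=1,2,\dots).\tag{7}$$
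Constants never depend on $N$, $\beta$ or $T$ unless indicated.

### Cells and blocks

**Lemma 7.** *There are a constant $\epsilon_0\in(0,1]$ and a partition of $V$ into cells such that:*

* *each cell lies in a ball of radius $r$;*
* *a ball of radius $Rr$, $R\ge1$, meets at most $CR^{d_f}$ cells;*
* *$p_{4N}(x,y)\ge\epsilon_0/v$ whenever $x$ and $y$ lie in the same cell.*

*Proof.* A maximal $r$-separated set gives a partition with the first two properties. We split each piece, contained in $B(z,r)$ say, into boundedly many cells.

Let $f_x=\sqrt v\,p_{2N}(x,\cdot)\in L^2(\mu)$. By (7), half the mass of $p_{2N}(x,\cdot)$ lies in $B(x,Cr)$. So $\|f_x\|^2\ge c$ by Cauchy–Schwarz, and
$$v\,p_{4N}(x,y)=\langle f_x,f_y\rangle\ge c-\tfrac12\|f_x-f_y\|^2 .$$
It therefore suffices to cover $\{f_x:x\in B(z,r)\}$ by balls of radius $C\epsilon$, their number depending only on $\epsilon$.

The function $\sqrt v\,p_N(x,\cdot)$ has norm at most $C$, and norm at most $\epsilon$ outside $B'=B(z,C_\epsilon r)$. The contraction $P^N1_{B'}$ has squared Hilbert–Schmidt norm $\sum_{y\in B'}\mu_yp_{2N}(y,y)\le C'_\epsilon$. It is thus within $\epsilon$ of a contraction of rank at most $C'_\epsilon/\epsilon^2$. Hence all the $f_x$ lie within $C\epsilon$ of a bounded subset of a space of that dimension. ∎

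Write $\mathbf x=(x,x')$. On $L^2(\mu\otimes\mu)$ let $D$ be multiplication by $1_{x=x'}$, and put
$$\Pi=P\otimes P,\qquad J=1+\sigma^2D,\qquad\mathsf A=J^{1/2}\Pi J^{1/2},\qquad M_n=(\Pi J)^{n-1}\Pi=J^{-1/2}\mathsf A^nJ^{-1/2}.$$
Let $M_n(\mathbf x,\mathbf y)$ be the kernel with respect to $\mu\otimes\mu$. Since $\mathsf A$ is self-adjoint, $\|\mathsf A\|=\lim_n\|M_n\|^{1/n}$.

For $K\ge2$, call $(\beta,N)$ *$K$-admissible* if there is $g:V^2\to[1,\infty)$ such that
$$\|\mathsf A\|\le e^{K/N},\qquad M_{4N}(\mathbf x,\mathbf y)\le\frac{g(\mathbf x)g(\mathbf y)}{v^2},\qquad\sup_z\sum_{\mathbf x\in B(z,r)^2}\mu_x\mu_{x'}e^{g(\mathbf x)/K}\le Kv^2.\tag{8}$$
We assume (8) in this section and let constants depend on $K$. We verify it in Sections 4 and 5.

For an integer $T\ge2$ and cells $A,B$, define the block partition function
$$Y(A,B)=\frac1v\sum_{x\in A}\mu_xE_x\Big[\prod_{j=0}^{TN}\xi(j,S_j);\ S_{TN}\in B\Big].$$
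Put $b(A)=\sup_B\mathbb E\log Y(A,B)$ and $b=\sup_Ab(A)$. By (7) and Lemma 7,
$$\mathbb EY(A,B)\le\min\big(1,Ce^{-c\,d(A,B)/(Tr)}\big),\qquad\sum_Be^{-\epsilon\,d(A,B)/r}\le C\epsilon^{-d_f}\quad(0<\epsilon\le1).\tag{9}$$

Some cell $A$ has $\sum_B\mathbb EY(A,B)=\mu(A)/v\ge c$. Since $\sum_B(\mathbb EY(A,B))^{1/2}\le CT^{d_f}$, some $B$ has $\mathbb EY(A,B)\ge cT^{-2d_f}$. Also $\mathbb EY^2\le2\|\mathsf A\|^{TN}\le2e^{KT}$. So (5) gives
$$-CT\le b\le0.\tag{10}$$

### Upper bound

Let $\nu$ be a probability measure whose support $\Sigma$ has diameter at most $Kr$. Write $Z_n(\nu;B)$ for the restriction of $Z_n(\nu)$ to $\{S_n\in B\}$. For $0<q<1$ put
$$\Theta_q(\nu)=\sum_B\mathbb EZ_{(T+1)N}(\nu;B)^q\ \ge\ \mathbb EZ_{(T+1)N}(\nu)^q .$$
Decompose a path according to the cells it occupies at multiples of $(T+1)N$. Use $(\sum a_i)^q\le\sum a_i^q$ and condition successively on the past. This gives
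$$\mathbb EZ_{m(T+1)N}(x)^q\le\big(\sup_\nu\Theta_q(\nu)\big)^m.\tag{11}$$
By concavity, averaging out the disorder at times $1,\dots,N-1$ can only increase $\Theta_q$. Applying (7) to $\nu P^N$, we obtain
$$\Theta_q(\nu)\le C\sum_{A,B}e^{-cq\,d(\Sigma,A)/r}\,\mathbb EY(A,B)^q.\tag{12}$$

Now take $q=T^{-1/2}$ and $a_T=(1-\sqrt q)^2$. By (6) and (9),
$$\mathbb EY(A,B)^q\le(\mathbb EY^q)^{1-\sqrt q}(\mathbb EY)^{q^{3/2}}\le C\exp\Big(qa_Tb(A)-cq^{3/2}\frac{d(A,B)}{Tr}\Big).$$
Sum over $B$, and use half of the exponential decay in (12) to sum over $A$. Both sums cost only a power of $T$, so
$$\frac1q\log\Theta_q(\nu)\le\sup_A\Big[a_Tb(A)-c\frac{d(\Sigma,A)}r\Big]+C\sqrt T\log T\le b+CT^{3/4}.\tag{13}$$
The last step uses (10).

### Lower bound

**Lemma 8.** *Let $Y=Y(A,B)$ and $n=(T+4)N$. Let $\nu$ be a finitely supported probability measure with $p_{4N}\ge\epsilon/v$ on $\operatorname{supp}\nu\times A$, where $\epsilon\in(0,1]$. Put $\zeta=\epsilon^5\,(\nu^{\otimes2}[g])^{-2}$. For every $m\ge1$:*

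*(a) If $\mathbb E\log Y\ge-C'T$, then $\mathbb E\log Z_{mn}(\nu)\ge\log\zeta+m(\mathbb E\log Y-C\log T)$.*

*(b) If $p>0$ and $\log\mathbb EY^p\ge-C'T$, then $\log\mathbb EZ_{mn}(\nu)^p\ge p\log\zeta+m(\log\mathbb EY^p-C\log T)$.*

*The constant $C$ may depend on $C'$ and $p$, but not on $\nu$ or $\epsilon$.*

*Proof.* For $1\le j\le m$, call the open time interval $((j-1)n,(j-1)n+4N)$ the $j$th *slab*, and $[(j-1)n+4N,jn]$ the $j$th *block*. Keep only paths that go from $A$ to $B$ in odd blocks and from $B$ to $A$ in even blocks.

If a path crosses the $j$th slab from $y$ to $x$, multiply its weight by $\epsilon_j/(v\,p_{4N}(y,x))\le1$. Here $\epsilon_1=\epsilon$, and $\epsilon_j=\epsilon_0$ for $j\ge2$. Call the result $Z'$, so that $Z'\le Z_{mn}(\nu)$.

Let $\mathcal G$ be generated by the disorder in the blocks, and let $Y_j$ be the partition function of block $j$. By construction,
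$$\mathbb E[Z'\mid\mathcal G]=\prod_{j=1}^m\epsilon_jY_j.\tag{14}$$
Let $\pi_j$ be the joint law of the initial point $x$ and the final point $y$ under the polymer measure of block $j$. Put
$$\Gamma_j=\pi_j^{\otimes2}[g(\mathbf x)g(\mathbf y)],\qquad H_j=\pi_j^{\otimes2}\big[e^{(g(\mathbf x)+g(\mathbf y))/(2K)}\big]\ge1 .$$
By reversibility, the triples $(Y_j,\Gamma_j,H_j)$ are i.i.d. copies of a triple $(Y,\Gamma,H)$.

Let $z_j(y,x)$ be the point-to-point partition function of slab $j$, divided by $\mu_x$. Then
$$\frac{Z'}{\mathbb E[Z'\mid\mathcal G]}=\sum\nu(y_0)\prod_{j=1}^m\pi_j(x_j,y_j)\frac{z_j(y_{j-1},x_j)}{p_{4N}(y_{j-1},x_j)}.$$
We have $\mathbb E[z_j(y,x)z_j(y',x')]=M_{4N}(\mathbf y,\mathbf x)$. By (8), the conditional second moment of this ratio is therefore at most $\nu^{\otimes2}[g]\prod_j\epsilon_j^{-2}\Gamma_j$. Given $\mathcal G$, $Z'$ is a positive polynomial in the slab variables. So (5) yields
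$$\exp\mathbb E[\log Z'\mid\mathcal G]\ge\zeta\prod_{j=1}^m\epsilon_0^5\,Y_j\Gamma_j^{-2}.\tag{15}$$

It remains to control $\Gamma$. The inequality $st\le(s+t)^2/4$ and the concavity of $(1+\log u)^2$ on $[1,\infty)$ give
$$\Gamma\le K^2(1+\log H)^2 .$$
With $w_A=e^{g/(2K)}1_{A\times A}$, condition (8) gives
$$\mathbb E[Y^2H]=v^{-2}\langle w_A,J^{1/2}\mathsf A^{TN}J^{1/2}w_B\rangle\le2Ke^{KT}.$$

(a) We have $\mathbb E\log H\le\log\mathbb E[Y^2H]-2\,\mathbb E\log Y\le CT$. Hence $\mathbb E\log\Gamma\le C\log T$ by Jensen's inequality. Take logarithms and expectations in (15).

(b) For $p\ge1$, use (14) and Jensen's inequality. For $p<1$ and a large constant $L$,
$$\mathbb E[Y^p;H>e^{LT}]\le e^{-pLT/2}\,\mathbb E[Y^2H]^{p/2}\le\tfrac12\mathbb EY^p .$$
On $\{H\le e^{LT}\}$ we have $\Gamma\le CT^2$. Thus $\mathbb E(Y\Gamma^{-2})^p\ge cT^{-4p}\,\mathbb EY^p$. Conclude using (15) and $\mathbb E[Z'^p\mid\mathcal G]\ge\exp(p\,\mathbb E[\log Z'\mid\mathcal G])$. ∎

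Choose $A,B$ with $\mathbb E\log Y(A,B)\ge b-1$. Apply Lemma 8(a) with $\nu=\delta_x$, $x\in A$, and let $m\to\infty$. This gives $(T+4)NF\ge b-C\log T$. By (11) and (13), $(T+1)NF\le b+CT^{3/4}$. Together with (10),
$$-C\le NF(\beta)\le0,\qquad b=TNF(\beta)+O(T^{3/4}).\tag{16}$$

Now suppose that $\nu$ has support of diameter at most $Kr$, and satisfies the hypothesis of Lemma 8 for this $A$ with $\zeta\ge c$. Lemma 8(a) with $m=1$, monotonicity in time, and (13) give
$$b-C\log T\le\mathbb E\log Z_{(T+1)N}(\nu)\le b+CT^{3/4}.\tag{17}$$
The upper bound needs only the condition on the support.

## 4. Graphs with $d_s<2$

### Proof of Theorem 3(a)

Choose $C_1$ with $P^t(x,y)\le C_1t^{-d_s/2}$. Take $\lambda=K'/N$, with $K'$ large in terms of $K_0$. Then $\sum_{t\ge1}e^{-\lambda t}C_1\sigma^2t^{-d_s/2}\le\frac12$, and so
$$\sum_{t_1+\dots+t_j\le n}\ \prod_{i=1}^jC_1\sigma^2t_i^{-d_s/2}\le2^{-j}e^{\lambda n}.\tag{18}$$

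Expand each $J=1+\sigma^2D$ in $M_n$. A term with $j$ collisions has $j+1$ time gaps. Bound the transition probabilities of the second walk by $C_1t_i^{-d_s/2}$, and sum over the intermediate positions of the first walk.

If we sum over both final points, the last gap contributes $1$. So the row sums of the symmetric operator $M_n$ are at most $2e^{\lambda n}$, and $\|\mathsf A\|\le e^\lambda$.

If we fix the final points, we use instead that some gap is at least $n/(j+1)$. This gives
$$M_n(\mathbf x,\mathbf y)\le Cp_n(x,y)\,n^{-d_s/2}e^{\lambda n}\sum_j(j+1)^22^{-j}.$$
So (8) holds with constant $g$. Apply (16) and (17) to point masses, taking $x\in A$ for the lower bound. ∎

### Proof of Theorem 2(a)

We use the polynomial chaos method of [AKQ, CSZ1]. With $n_0=0$,
$$Z_n(x_0)=1+\sum_{j\ge1}\ \sum_{0<n_1<\dots<n_j\le n}\ \sum_{x_1,\dots,x_j}\ \prod_{i=1}^jp_{n_i-n_{i-1}}(x_{i-1},x_i)\,\mu_{x_i}(\xi(n_i,x_i)-1).$$
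The terms are orthogonal. By (18), for $n\le tN_k$ the $j$th term has variance at most $C_t2^{-j}$. By Fatou's lemma the same bound holds for $\mathcal Z_t(x)$. So it suffices to treat finitely many $j$ jointly.

Fix $j$. Tuples with a time gap below $\epsilon N_k$ contribute variance $O(\epsilon^{1-d_s/2})$. By (1), tuples with a point farther than $RN_k^{1/d_w}$ from the start contribute variance tending to $0$ as $R\to\infty$, uniformly in $k$. Remove both kinds with continuous cutoffs.

By (L3), we may then replace the rescaled discrete kernel by its limit. That limit is continuous and compactly supported in $\{t_1<\dots<t_j\}$. So it is a uniform limit, within a fixed compact set, of linear combinations of products $\prod_if_i(t_i,x_i)$, where the $f_i$ are continuous and have disjoint time supports.

For such a product the discrete sum factorizes into the linear statistics
$$\tau N_k^{-d_s/2}\sum_{n\le tN_k}\ \sum_{y:\ d(x_k,y)\equiv n\ (\mathrm{mod}\ \tau)}f_i(n/N_k,\iota_ky)\,\mu_y(\xi(n,y)-1).$$
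By (L2), their covariances converge to those of $\hat\beta\int f_i\,d\mathcal W$. The variables $(\xi-1)/\sigma$ have bounded fourth moments, so Lyapunov's central limit theorem gives joint convergence. The products of the limits are the required multiple Wiener integrals. ∎

### Proof of Theorem 2(b)

Let $L(t)=\mathbb E\log\mathcal Z_t(o)$. Let $f^-\le f^+$ be the lower and upper limits of $N_kF(\beta_k)$, which are finite by (16). By part (a) and Lemma 6, $L(t)=\lim_k\mathbb E\log Z_{\lfloor tN_k\rfloor}(o)$, so $L$ is nonincreasing. Theorem 3(a) gives
$$\limsup_{t\to\infty}L(t)/t\le f^- .$$

For the converse, fix $T$ and put $q=T^{-1/2}$, $N=N_k$ and $F=F(\beta_k)$. By Theorem 3(a), some $x$ has
$$q^{-1}\log\mathbb EZ_{(T+1)N}(x)^q\ge TNF-CT^{3/4}\ge-CT.\tag{19}$$
Choose $x'\in B(o,CRr)$ with $B(x',Rr)$ isomorphic to $B(x,Rr)$. The $q$th moments at $x$ and $x'$ differ by at most
$$\sup_yP_y\big(S\text{ leaves }B(y,Rr-1)\text{ by time }(T+1)N\big)^q .$$
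By the exit estimate that follows from (1) [Ba, Lemma 4.21], this tends to $0$ as $R\to\infty$, uniformly in $k$. So for a suitable $R=R(T)$, (19) also holds at $x'$, with a larger $C$ that does not depend on $T$.

The first inequality in (13) now gives a cell $A$ with
$$a_Tb(A)-c\,d(x',A)/r\ge TNF-CT^{3/4}.$$
Since $b(A)\le0$ and $1/a_T=1+O(T^{-1/4})$, we get $d(x',A)\le CTr$ and $b(A)\ge TNF-CT^{3/4}$. In particular $A\subset B(o,C_Tr)$.

If $\tau=2$, each cell lies in one parity class. Let $o_k$ be $o$ or a neighbour of $o$, chosen to have the parity of $A$. By (L1), (L3) and the positivity of $\bar p$, there is $\epsilon_T>0$ with $p_{4N}(o_k,\cdot)\ge\epsilon_T/v$ on $A$ for large $k$. Lemma 8(a) gives
$$\mathbb E\log Z_{m(T+4)N_k}(o_k)\ge-C_T+m\big(TN_kF(\beta_k)-CT^{3/4}\big).$$
Let $k\to\infty$, then $m\to\infty$, then $T\to\infty$. We obtain $\liminf_tL(t)/t\ge f^+$. ∎

### Proof of Theorem 2(c)

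Give each edge weight $\frac14$, so that $\mu_x=1$ for $x\ne o$. Then (1) holds with $d_f=\log_23$ and $d_w=\log_25$ [Ba, Corollary 6.11]. Let $X$ be the unbounded gasket, $N_k=5^k$ and $\iota_kx=2^{-k}x$. Conditions (L1) and (L2) hold with $\chi=\tau=1$.

The rescaled walk converges in law to Brownian motion on $X$, which has a continuous positive density [BP]. By Arzelà–Ascoli, (L3) follows once the rescaled kernels are equicontinuous.

The edges are partitioned into unit triangles. Summing $(f(x)+f(y)+f(z))^2\ge0$ over these triangles shows that the spectrum of $P$ lies in $[-\frac12,1]$. Hence $\|(I-P)P^n\|\le C/n$. With (1), this bounds both $|p_{n+1}-p_n|$ and the Dirichlet energy of $p_n(x,\cdot)$ by $Cn^{-1-d_s/2}$. The effective resistance between $y$ and $y'$ is at most $Cd(y,y')^{d_w-d_f}$ [BCK]. Therefore
$$n^{d_s}|p_n(x,y)-p_n(x,y')|^2\le C\big(d(y,y')/n^{1/d_w}\big)^{d_w-d_f}.$$
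This proves equicontinuity.

A ball of radius $R<2^{j-1}$ contains at most one corner of the triangles of side $2^j$. So it lies in one such triangle, or in two that share a corner. Either it contains $o$, or it has a copy within distance $2^{j+1}$ of $o$. Thus the graph is linearly repetitive.

By (b), $5^kF(\hat\beta_k(3/5)^{k/2})$ tends to a limit $f(\hat\beta)$ whenever $\hat\beta_k\to\hat\beta>0$. Hence $f$ is continuous and the convergence is locally uniform. Shifting $k$ by one gives $f(\sqrt{5/3}\,\hat\beta)=5f(\hat\beta)$. Put $\Psi(\log\hat\beta)=-f(\hat\beta)\hat\beta^{-4/(2-d_s)}$. This function is periodic and does not depend on the law of $\omega$. It is positive by [KKN, Theorem 1.3]. ∎

### Proof of Theorem 2(d)

Let $G_w$ be $\mathbb Z$ with unit edge weights and a loop of weight $w>0$ at each vertex. Its walk has variance $2/(w+2)$ per step. Take $N_k=k$ and $\beta_k=k^{-1/4}$. By (b), Brownian scaling and [KKN, Theorem 1.3], $kF_{G_w}(\beta_k)\to-c(w+2)$, with $c>0$ independent of $w$.

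Let $G$ agree with $G_2$, except that the loops on $\bigcup_j[2^j,2^j+j]$ have weight $1$. It satisfies (1) by [De]. From any point within $O(\sqrt n)$ of the origin, the walk spends expected time $O(\sqrt n\log^2n)$ in the modified set up to time $n$. The martingale central limit theorem and the equicontinuity argument above show that $G$ satisfies (L1)–(L3) with the same limit data as $G_2$. So $\lim_tL(t)/t=-4c$.

But $G$ contains arbitrarily long intervals of $G_1$. Theorem 3(a) therefore gives $\liminf_kkF_G(\beta_k)\ge-3c$. ∎

## 5. The plane: free energy and moments of order below one

From now on $G=\mathbb Z^2$ and $N$ is given by (2). Let $u_j=\sum_zp_j(0,z)^2=\binom{2j}j^216^{-j}$. The classical asymptotics of the complete elliptic integral give
$$\hat u(\lambda):=\sum_{j\ge1}e^{-\lambda j}u_j=\frac1\pi\log\frac{16}\lambda-1+o(1)\qquad(\lambda\to0).$$
So for every $C_2$ there is $\Lambda$ such that, for small $\beta$,
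$$\hat u(\Lambda/N)\le\sigma^{-2}-C_2.\tag{20}$$

**Lemma 9.** *Condition (8) holds with $g=C\ell$, where $\ell(\mathbf x)=1+\log_+\big(\sqrt N/(1+|x-x'|)\big)$.*

For sufficiently negative $\theta$, the kernel bound in (8) is proved in [BN]. We give a short proof for all $\theta$.

*Proof.* Take $\lambda=\Lambda/N$ as in (20) with $C_2=1$. Decomposing at the first and last collision gives
$$M_n=\Pi^n+\sigma^2\sum_{\substack{a+k+l=n\\ a,l\ge1,\ k\ge0}}\Pi^l\,\mathsf U_k\,\Pi^a,\qquad\mathsf U_k=\sum_{j_1+\dots+j_s=k}\ \prod_{i=1}^s\sigma^2D\Pi^{j_i}D,\qquad\mathsf U_0=D .$$
The operator $\mathsf U_k$ is a convolution on the diagonal. Its total mass $U_k$ satisfies
$$\sigma^2\sum_ke^{-\lambda k}U_k=\frac{\sigma^2}{1-\sigma^2\hat u(\lambda)}\le1.$$
Hence $\|M_n\|\le1+ne^{\lambda n}$, and so $\|\mathsf A\|\le e^\lambda$.

In the coordinates $z_1\pm z_2$, the law $p_j(0,z)^2/u_j$ is that of two independent copies of $2X_j-j$, where $\mathbb P(X_j=i)=\binom ji^2/\binom{2j}j$. This hypergeometric variable has variance at least $j/8$. Its generating polynomial has only real zeros, so it is a sum of independent Bernoulli variables. A Bernoulli sum of variance $s^2$ has characteristic function bounded by $e^{-s^2(1-\cos t)}$, and hence atoms at most $C/s$. So for $k\ge1$ the kernel of $\mathsf U_k$ is at most $CU_k/k$, and $\|\mathsf U_k\|_{1\to2}\le CU_k/\sqrt k$. We also have
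$$\|D\Pi^a\delta_{\mathbf x}\|_1=p_{2a}(x,x'),\quad\|D\Pi^a\delta_{\mathbf x}\|_2\le Ca^{-3/2},\quad\|\Pi^l\|_{1\to2}\le C/l,\quad\|\Pi^lD\|_{2\to2}\le C/\sqrt l .$$

Let $N<n\le2N$. One of $a,k,l$ is at least $N/3$. In each of the three cases, these bounds give
$$\|\Pi^l\mathsf U_k\Pi^a\delta_{\mathbf x}\|_2\le C\,U_k\big(p_{2a}(x,x')+N^{-1}\big)(Nl)^{-1/2}.$$
Sum over $a,k,l\le2N$, using $\sum_{a\le2N}p_{2a}(x,x')\le C\ell(\mathbf x)$. We get $\sum_{N<n\le2N}\|M_n\delta_{\mathbf x}\|_2\le C\ell(\mathbf x)$.

Now $M_{2N}=(\Pi J)^{2N-n}M_n$, and the first factor has bounded norm. So $\|M_{2N}\delta_{\mathbf x}\|_2\le C\ell(\mathbf x)/N$. Cauchy–Schwarz applied to $M_{4N}=M_{2N}JM_{2N}$ gives the second condition in (8). The third holds because $1/|x|$ is locally integrable on $\mathbb R^2$. ∎

**Proof of Theorem 3(b).** Given a cell $A$, translate $\nu_N$ by a point of $A$. This does not change the law of $Z_n(\nu_N)$. The translate has the parity of $A$ and lies within $C\sqrt N$ of it. By the local central limit theorem, it satisfies the hypothesis of Lemma 8 with $\epsilon\ge c$. Since $\nu_N\le C/N$, we have $\nu_N^{\otimes2}[g]\le C$, so $\zeta\ge c$. Apply (16) and (17). ∎

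**Proof of Theorem 1 for $F$.** By (3), Lemma 6 and Theorem 3(b),
$$\limsup_{\beta\to0}\big|NF(\beta)-T^{-1}\mathbb E\log\mathscr Z_T^\theta(\varphi)\big|\le CT^{-1/4}.$$
Since $NF$ is bounded, both $\lim_\beta NF(\beta)$ and $\lim_TT^{-1}\mathbb E\log\mathscr Z_T^\theta(\varphi)$ exist, and they are equal. Monotonicity in time extends the second limit to real $t$.

As $N\sim e^{\theta-\alpha}e^{\pi/\sigma^2}$, this proves both formulas for $c_0$, and also its universality. The bound $c_0<0$ is that of [BCT]. Finally (5) gives $-F\le F_2/(2(2^\eta-1))$, so $c_0\ge-8e^{-\pi}$. ∎

For the moments we prove that, for every $p>0$,
$$|NF_p|\le C_p,\qquad\log\mathbb EZ_{TN}(\nu_N)^p=TNF_p+O_p(\log T)\qquad(T\ge3).\tag{21}$$
This completes the proof of Theorem 1. Indeed, (21) at a larger exponent gives uniform integrability, so the $p$th moments converge in (3). The argument just given then applies. That $c_p\ne0$ for $p\ne1$ follows from [BN, Theorem 1.5].

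Put $b_p=\sup_{A,B}\log\mathbb EY(A,B)^p$, so that $b_p\ge pb\ge-CT$. Lemma 8(b) gives
$$(T+4)NF_p\ge b_p-C\log T,\qquad\log\mathbb EZ_{(T+4)N}(\nu_N)^p\ge b_p-C\log T.\tag{22}$$

**Proof of (21) for $p<1$.** Here $b_p\le0$. By (9),
$$\sum_B\mathbb EY(A,B)^p\le e^{(1-1/T)b_p}\sum_B(\mathbb EY(A,B))^{p/T}\le CT^4e^{b_p}.$$
By (11) and (12), both $(T+1)NF_p$ and $\log\mathbb EZ_{(T+1)N}(\nu_N)^p$ are at most $b_p+C\log T$. Combine this with (22) and monotonicity in time. ∎

## 6. The plane: moments of order above one

Fix $p>1$ and an even integer $k>p$. On $\ell^2((\mathbb Z^2)^k)$ now put $\Pi=P^{\otimes k}$ and $J(\mathbf x)=\mathbb E\prod_i\xi(1,x_i)$, and define $\mathsf A$ and $M_n$ as before. For $\delta\in(0,1)$ put $Q=P^{\lceil\delta N\rceil}$ and $\bar Q=I-Q^2$.

**Lemma 10.** *For small $\beta$ and $N\ge1/\delta$, we have $\|\mathsf A\|\le e^{C/N}$ and $\|\bar Q^{\otimes k}(\Pi J)^N\|\le C\sqrt\delta$, with $C$ independent of $\delta$.*

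*Proof.* For a pair $e=\{i,j\}$ let $D_e=1_{x_i=x_j}$. We have $\mathbb E\xi^m=1+\binom m2\sigma^2+O(\sigma^3)$, with no error when $m\le2$. Therefore
$$0\le\mathsf V:=J-1\le\sigma^2\sum_eD_e+C\sigma^3\sum_{e\ne e'}D_eD_{e'}.\tag{23}$$
Let $\mathsf G=\sum_{n\ge1}e^{-\lambda n}\Pi^n$. Then $\|D_e\mathsf GD_e\|\le\hat u(\lambda)$. Schur's test gives $\|\Pi^nD_e\|\le Cn^{-1/2}$ and, for $e\ne e'$, $\|\Pi^nD_eD_{e'}\|\le C/n$. Hence $\|D_{e''}\mathsf GD_eD_{e'}\|\le C$ for every $e''$.

We also have $\|D_e\mathsf GD_{e'}\|\le C$ for $e\ne e'$, uniformly in $\lambda$. This is the estimate of [DFT], and we recall the proof. We may take $e=\{1,2\}$, and $e'=\{2,3\}$ or $\{3,4\}$. Use Fourier variables $t_1,\dots,t_k$. Fix $t_1+t_2+t_3$ in the first case, and $t_1+t_2$ and $t_3+t_4$ in the second. Fix the uninvolved variables too. The transform of a function in the range of $D_e$ then depends only on $t_3$, and that of a function in the range of $D_{e'}$ only on $t_1$. The multiplier of $\mathsf G$ is bounded by $C/(|t_1|_*^2+|t_3|_*^2)$, where $|\cdot|_*$ is the distance on the torus to $\{0,(\pi,\pi)\}$. This kernel is bounded on $L^2$, by Schur's test with weight $1/|t|_*$.

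Let $\mathsf V_a$ denote the terms on the right of (23). Since $\mathsf G$ has a nonnegative kernel, $\|\mathsf V^{1/2}\mathsf G\mathsf V^{1/2}\|$ is at most the norm of the block matrix $(\mathsf V_a^{1/2}\mathsf G\mathsf V_{a'}^{1/2})$. That norm is at most $\sigma^2(\hat u(\lambda)+C)$. By (20), it is at most $1-\sigma^2$ for a suitable $\lambda=\Lambda/N$. Therefore
$$\mathsf R:=\sum_{n\ge1}e^{-\lambda n}M_n=\mathsf G+\mathsf G\mathsf T\mathsf G,\qquad\mathsf T=\mathsf V^{1/2}(1-\mathsf V^{1/2}\mathsf G\mathsf V^{1/2})^{-1}\mathsf V^{1/2},\qquad\|\mathsf T\|\le C .$$
Positivity of the kernels gives $\|M_n\|\le e^{\lambda n}\|\mathsf R\|$, so $\|\mathsf A\|\le e^\lambda$.

The spectral theorem gives $\|\bar Q^{\otimes k}\Pi^n\|\le C\min(1,\delta N/n)$. Summing over $n$, we get
$$\|\bar Q^{\otimes k}\mathsf G\|\le C\sqrt\delta\,N,\qquad\|\bar Q^{\otimes k}\mathsf GD_e\|\le C\sqrt{\delta N},\qquad\|D_e\mathsf G\|\le C\sqrt N .$$
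Since $\mathsf T$ is supported on the union of the diagonals, $\|\bar Q^{\otimes k}\mathsf R\|\le C\sqrt\delta\,N$. Now
$$\bar Q^{\otimes k}J^{-1/2}\mathsf A^N=\bar Q^{\otimes k}\mathsf RJ^{1/2}\,(e^\lambda-\mathsf A)\mathsf A^{N-1}.$$
On the nonnegative spectral subspace of $\mathsf A$, the factor $(e^\lambda-\mathsf A)\mathsf A^{N-1}$ has norm at most $C/N$. So the left side has norm at most $C\sqrt\delta$ there. Multiplication by $(-1)^{|x_1|_1}$ anticommutes with $\mathsf A$ and commutes with $J$ and $\bar Q^{\otimes k}$. Hence the same bound holds on the negative spectral subspace. Finally $(\Pi J)^N=J^{-1/2}\mathsf A^NJ^{1/2}$. ∎

**Proof of (21) for $p>1$.** Fix $s\in(0,1)$ with $\|\cdot\|_p\le\|\cdot\|_1^{1-s}\|\cdot\|_k^s$.

*Lower bound on $F_p$.* Lemma 10 gives $\|Y(A,B)\|_k\le Ce^{CT}$, so $b_p\le CT$. By (9),
$$\sum_B\|Y(A,B)\|_p\le e^{(1-1/T)b_p/p}\sum_B\big(\|Y\|_1^{1-s}\|Y\|_k^s\big)^{1/T}\le CT^4e^{b_p/p}.$$
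The measure $\nu_N\le C/N$ charges boundedly many cells. Hence, using (22),
$$\log\mathbb EZ_{TN}(\nu_N)^p\le b_p+C\log T\le\min\big(CT,\ (T+4)NF_p+C\log T\big).\tag{24}$$

*Upper bound on $F_p$.* Let $\mathsf Z_j(x,y)$ be the point-to-point partition function over the time interval $((j-1)N,jN]$, so that $\mathbb E\,\mathsf Z_j^{\otimes k}=(\Pi J)^N$. For a random kernel $\mathsf K$ with translation invariant law, put
$$[\mathsf K]=\sum_y\|(Q\mathsf KQ)(0,y)\|_p .$$
For independent kernels, Minkowski's inequality gives $[\mathsf KQ^2\mathsf K']\le[\mathsf K][\mathsf K']$.

Let $\mathsf K_a=\mathsf Z_1\bar Q\mathsf Z_2\bar Q\cdots\bar Q\mathsf Z_a$ and $X_y=(Q\mathsf K_aQ)(0,y)$. Lemma 10 and the entrywise bound $|\bar Q|\le I+Q^2$ give, respectively,
$$\|X_y\|_k\le C_\delta N^{-1}(C\sqrt\delta)^{a/k},\qquad\|X_y\|_1\le C2^aN^{-1}e^{-c|y|/\sqrt{aN}}.$$
Interpolating and summing over $y$ gives $[\mathsf K_a]\le C_\delta\,a2^a(C\sqrt\delta)^{as/k}$. Fix $\delta$ so small that $\sum_aa[\mathsf K_a]\le C$.

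Put $\psi_n=\max_{0\le l\le n}[\mathsf Z_1\cdots\mathsf Z_l]$, so that $\psi_0=1$. In $\mathsf Z_1\cdots\mathsf Z_{i+j}$, insert $I=Q^2+\bar Q$ between consecutive factors. Group the terms according to the nearest $Q^2$, if any, on each side of $\mathsf Z_i$, and resum outside these two positions. The middle piece is a copy of $\mathsf K_a$, and it has at most $a$ possible positions. Hence
$$\psi_{i+j}\le C\psi_i\psi_j .$$
Since $\|Z_{nN}(\delta_0Q)\|_p\le\psi_n$, it follows that $TNF_p\le p\log(C\psi_T)$.

It remains to bound $\psi_T$. For $l\le T$ let $X'_y=(Q\mathsf Z_1\cdots\mathsf Z_lQ)(0,y)$. Then $X'_y\le CN^{-1}Z_{lN}(\delta_0Q)$. The measure $\delta_0Q$ is dominated by a combination of translates of $\nu_N$ with bounded total weight. So
$$\|X'_y\|_p\le CN^{-1}\|Z_{TN}(\nu_N)\|_p .$$
Interpolation as above also gives $\|X'_y\|_p\le CN^{-1}e^{CT-c|y|/\sqrt{TN}}$. Use the first bound for $|y|\le C'T^{3/2}\sqrt N$, with $C'$ large, and the second elsewhere. We get $\psi_T\le CT^3\|Z_{TN}(\nu_N)\|_p$. Therefore
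$$0\le TNF_p\le\log\mathbb EZ_{TN}(\nu_N)^p+C\log T .$$
Together with (24), this proves (21), and hence Theorem 1. ∎
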